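\documentclass[11pt]{amsart}

\usepackage{parskip}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand\R{\mathbb{R}}
\newcommand\A{\mathcal{A}}
\newcommand\B{\mathcal{B}}
\newcommand\CV{\mathcal{V}}
\newcommand\CN{\mathcal{N}}
\newcommand\CE{\mathcal{E}}
\newcommand\CH{\mathcal{H}}
\newcommand\bH{\mathbf{H}}
\newcommand\bD{\mathbf{D}}
\newcommand\bI{\mathbf{I}}
\newcommand\bG{\mathbf{G}}
\newcommand\bJ{\mathbf{J}}
\newcommand\bM{\mathbf{M}}
\newcommand\bp{\mathbf{p}}
\newcommand\hN{\widehat{\mathcal{N}}}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\newcommand\del{\partial}
\newcommand\ext{\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\newcommand{\res}{\mathbin{\llcorner}}

\newtheorem{theorem}{Theorem}[section]
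\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Rectifiability and Minkowski bounds for branch sets]{Rectifiability and Minkowski Bounds for the Branch Set of Stationary Varifolds with Epsilon-Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ belong to a class of stationary integral $n$-varifolds in $B^{n+k}_2(0)$ with an $\eps$-regularity property near planes of multiplicity at most $Q$. Krummel, Minter and Wickramasekera showed that the branch points of $V$ of density at most $Q$ form a set of Hausdorff dimension at most $n-2$. Under weaker hypotheses, we prove that this set is countably $(n-2)$-rectifiable, and that near each of its points the branch points of the same density have finite $(n-2)$-dimensional upper Minkowski content. When $n=2$ the branch points of each density are isolated from one another, as those authors conjectured.

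The result applies to stationary Lipschitz $2$-valued graphs, and to stable codimension one varifolds without classical singularities of density $<Q$. We also show that the branch set of every stationary $C^{1,\alpha}$ multi-valued graph is countably $(n-2)$-rectifiable and has zero $2$-capacity. This proves the conjecture to which Luchese reduced the compactness of branched stable minimal immersions.

The proof uses no center manifold. It rests on a frequency function for the average-free part of the graph, which we show to be approximately monotone at all the relevant branch points, whatever their planar frequency.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{branch point} of a stationary integral $n$-varifold $V$ is a singular point at which some tangent cone is supported on a plane. Such a cone does not distinguish the point from a regular one, so stratification by tangent cones gives no information on the set $\B_V$ of branch points. A recent preprint \cite{OAI26} bounds the dimension of the whole singular set by $n-1$. For the branch set, complex varieties suggest that the natural dimension is $n-2$. Once this dimension is known, one asks whether the set is rectifiable and whether its measure is finite.

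These finer questions are best understood for minimisers. For Dirichlet minimising $Q$-valued functions, De~Lellis--Marchese--Spadaro--Valtorta \cite{DLMSV18} proved rectifiability of the singular set and a Minkowski bound for the points of top multiplicity, using the methods of Naber--Valtorta \cite{NV17}. For area minimising currents, Almgren's dimension bound \cite{Alm00} has been improved to rectifiability by Krummel--Wickramasekera (see \cite{KW26} and the references there) and by De~Lellis--Skorobogatova and De~Lellis--Minter--Skorobogatova \cite{DS23, DLMS23}. Caldini--Skorobogatova \cite{CS25} obtained Minkowski bounds for the top density flat singularities of such currents whose singularity degree is at least $1+\delta$. For hypersurfaces minimising area mod $p$, rectifiability is due to Skorobogatova \cite{Sko23}, and the two-dimensional case is described in \cite{SSS25}.

Less is known without minimality. For stationary \emph{two-valued} $C^{1,\alpha}$ graphs, Simon--Wickramasekera \cite{SW16} proved the dimension bound $n-2$ and Krummel--Wickramasekera \cite{KW21} proved countable rectifiability. For stationary two-valued Lipschitz graphs, Hirsch--Spolaor \cite{HS24} bounded the dimension of the singular set by $n-1$. Krummel--Minter--Wickramasekera \cite{KMW26} then proved
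$$\dim_{\CH}\big(\B_V\cap\{\Theta_V\leq Q\}\big)\leq n-2$$
for classes of varifolds with an $\eps$-regularity property up to multiplicity $Q$. Their theorem is our starting point. Luchese \cite{Luc26a} used it to obtain the same bound for stationary $C^{1,\alpha}$ graphs with any number of values. He subsequently \cite{Luc26b} reduced a compactness question for stable immersions to the conjecture that, in codimension one, these branch sets have zero $2$-capacity. Stanbury \cite{Sta26} proved rectifiability for the linearised problem, namely for $Q$-valued $C^1$ harmonic functions. He also proved the compactness statement when $n=2$, and records the capacity question for limits of stable immersions as open when $n\geq3$.

In this paper we prove rectifiability and a sharp Minkowski bound in the setting of \cite{KMW26}, and we settle the capacity conjecture in every dimension and codimension.

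\subsection{Main results}

Fix integers $n\geq2$, $k\geq1$, $Q\geq2$, and let $P_0=\{0\}\times\R^n\subset\R^k\times\R^n$. We write $\A_Q(\R^k)$ for the space of unordered $Q$-tuples of points of $\R^k$, and $\mathbf{v}(u)$ for the varifold of the graph of a Lipschitz function $u=\sum_{\nu=1}^Q\llbracket u_\nu\rrbracket$. The average of $u$ is $u_a=Q^{-1}\sum_\nu u_\nu$, and its average-free part is $u_f=\sum_\nu\llbracket u_\nu-u_a\rrbracket$. Balls without a superscript lie in $\R^n$, and $B_r=B_r(0)$. A set is \emph{$\tau$-separated} if distinct points of it are at distance at least $\tau$. It is \emph{countably $(n-2)$-rectifiable} if countably many Lipschitz images of $\R^{n-2}$ cover $\CH^{n-2}$-almost all of it.

Let $\CV$ be a set of stationary integral $n$-varifolds in $B^{n+k}_2(0)$ which is closed under rotations and homotheties. This means that $(\Gamma\circ\eta_{X,\rho})_\#V\res B_2^{n+k}(0)\in\CV$ whenever $V\in\CV$, $\Gamma\in SO(n+k)$ and $0<2\rho<2-|X|$, where $\eta_{X,\rho}(Y)=(Y-X)/\rho$. Put
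$$\B^{Q'}_V:=\B_V\cap\{\Theta_V=Q'\},\qquad \hat E_V^2:=\int_{\R^k\times B_1}\dist^2(X,P_0)\,\ext\|V\|(X).$$

\begin{defn}\label{defn:eps}
The class $\CV$ has the \emph{weak $\eps$-regularity property up to multiplicity $Q$} if there are $\eps,\alpha\in(0,1)$ and $C<\infty$ with the following property. Let $V\in\CV$ be non-zero, with $\|V\|(B_2^{n+k}(0))<(Q+\frac12)\omega_n2^n$ and $\hat E_V<\eps$, and let $\widetilde V=V\res B^{n+k}_{15/8}(0)$. Then for some $Q'\leq Q$ and some Lipschitz $u:B_{1/2}\to\A_{Q'}(\R^k)$:
\begin{itemize}
\item[(I)] $\widetilde V\res(\R^k\times B_{1/2})=\mathbf{v}(u)$ and $\sup|u|+\Lip(u)\leq C\hat E_V$;
\item[(II)] at each $X=(y,z)\in\B_V^{Q'}$ lying on the graph of $u$, the varifold $V$ has a unique tangent cone $Q'|P_X|$, and
$$r^{-n-2}\int_{\R^k\times B_r(z)}\dist^2(Y,X+P_X)\,\ext\|\widetilde V\|(Y)\leq Cr^{2\alpha}\qquad\text{for }0<r<1/4.$$
\end{itemize}
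\end{defn}

These are condition (A) and a special case of condition (C)(2) of \cite[Definition 1.2]{KMW26}. So every class considered there satisfies Definition \ref{defn:eps}. We do not assume generalised-$C^{1,\alpha}$ regularity, any estimate at non-flat singularities, or closure of $\CV$ under limits or decompositions.

\begin{thmx}\label{thm:A}
Let $\CV$ have the weak $\eps$-regularity property up to multiplicity $Q$. Let $V\in\CV$, $Q'\in\{2,\dotsc,Q\}$ and $X_0\in\B_V^{Q'}$. Then there are $\rho>0$ and $C<\infty$ such that $S:=\B_V^{Q'}\cap\overline B^{n+k}_\rho(X_0)$ is compact and:
\begin{enumerate}
\item[(i)] for all $X\in\R^{n+k}$ and $0<\tau\leq r$,
$$\CH^{n+k}\big(\{Y:\dist(Y,S\cap B^{n+k}_r(X))<\tau\}\big)\leq C\tau^{k+2}r^{n-2},$$
and $\CH^{n-2}(S\cap B_r^{n+k}(X))\leq Cr^{n-2}$;
\item[(ii)] $S$ is countably $(n-2)$-rectifiable;
\item[(iii)] if $n=2$, then $S=\{X_0\}$.
\end{enumerate}
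In particular, $\B_V\cap\{\Theta_V\leq Q\}$ is countably $(n-2)$-rectifiable.
\end{thmx}

\begin{remark}
When $n=2$, it is shown in \cite{KMW26} that $\B_V^Q$ is a union of two discrete sets. The possibility remained that points of planar frequency $<2$ accumulate at a point of planar frequency $\geq2$. Part (iii) excludes this, as conjectured in \cite[Remark 1.6]{KMW26}.
\end{remark}

\begin{remark}
The product of $\{y^2=x^3\}\subset\mathbb{C}^2$ with $\R^{n-2}$ shows that the exponents in (i) are sharp. The constants cannot both be independent of $V$: for a polynomial $f$ with many simple roots, the curves $\{y^2=t^2f(x)^3\}$ have many branch points and converge to a double plane as $t\to0$. We do not claim that the measure of $\B_V^{Q'}$ is finite near singular points outside $\B^{Q'}_V$, such as branch points of higher density.
\end{remark}

As recorded in \cite[Section 1.1]{KMW26}, the $\eps$-regularity property holds for stationary Lipschitz $2$-valued graphs by \cite{BKMW25}. By \cite{MW24} it also holds for the class $\mathcal{S}_Q$ of stationary integral $n$-varifolds in $B_2^{n+1}(0)$ with stable regular part and no classical singularities of density $<Q$. This gives the following.

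\begin{corollary}
Suppose that either \textnormal{(a)} $V$ is the stationary graph of a Lipschitz $2$-valued function and $\B=\B_V$, or \textnormal{(b)} $V\in\mathcal{S}_Q$ and $\B=\B_V^Q$. Then $\B$ is countably $(n-2)$-rectifiable. Each point of $\B$ has a neighbourhood in which $\B$ has finite $\CH^{n-2}$-measure and finite $(n-2)$-dimensional upper Minkowski content. If $n=2$, then $\B$ is discrete.
\end{corollary}

We deduce Theorem \ref{thm:A} from a statement about a single graph, whose Lipschitz constant need not be small.

\begin{thmx}\label{thm:B}
Let $\Omega\subset\R^n$ be open, and let $u:\Omega\to\A_Q(\R^k)$ be Lipschitz with $\mathbf{v}(u)$ stationary in $\R^k\times\Omega$. Let $\alpha\in(0,1)$ and $\Lambda\geq1$, and assume:
\begin{itemize}
\item[(G)] if $B_r(x)\subset\Omega$, $r\leq t\leq1/\Lambda$, and $\ell$ is an affine map with $\max_\nu|u_\nu-\ell|\leq tr$ on $B_r(x)$, then $\max_\nu|Du_\nu-D\ell|\leq\Lambda t^\alpha$ a.e.\ on $B_{r/\Lambda}(x)$.
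\end{itemize}
Let $Z$ be the set of $z\in\Omega$ for which there is an affine map $\ell_z$ with
\begin{equation}\label{E:Z}
\max_\nu|u_\nu(x)-\ell_z(x)|\leq\Lambda|x-z|^{1+\alpha}\qquad\text{for all }x\in\Omega.
\end{equation}
Suppose that $z_0\in Z$ and that $u_f$ does not vanish identically on any neighbourhood of $z_0$. Then there are $\rho>0$ and $C<\infty$ such that $Z_*:=Z\cap\overline B_\rho(z_0)$ satisfies:
\begin{enumerate}
\item[(i)] for $x\in\R^n$ and $0<\tau\leq r$, every $\tau$-separated subset of $Z_*\cap B_r(x)$ has at most $C(r/\tau)^{n-2}$ elements;
\item[(ii)] $Z_*$ is countably $(n-2)$-rectifiable;
\item[(iii)] if $n=2$, then $Z_*=\{z_0\}$.
\end{enumerate}
\end{thmx}

Condition (G) is automatic for $C^{1,\alpha}$ functions. Following \cite{Luc26a}, we say that $u$ is $C^{1,\alpha}$ if it is differentiable everywhere, its jet $\sum_\nu\llbracket(u_\nu,Du_\nu)\rrbracket$ is continuous, and $Du$ is $\alpha$-H\"older continuous. Let $\B_u$ be the set of points having no neighbourhood on which $u$ is a sum of $Q$ single-valued $C^1$ functions. Let $\mathcal{K}_u$ be the set where all $Q$ values of the jet coincide.

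\begin{thmx}\label{thm:C}
Let $u\in C^{1,\alpha}_{\mathrm{loc}}(\Omega;\A_Q(\R^k))$ have stationary graph. Then $\B_u$ is countably $(n-2)$-rectifiable and has zero Sobolev $2$-capacity. Moreover $\B_u\cap\mathcal{K}_u$, which is all of $\B_u$ when $Q=2$, has finite $(n-2)$-dimensional upper Minkowski content in every compact subset of $\Omega$.
\end{thmx}

\begin{remark}
The capacity statement for $k=1$ is the conjecture in \cite{Luc26b}. Assuming it, Luchese \cite[Section 4]{Luc26b} proves compactness, under locally uniform mass bounds, of the class of two-sided stable minimal immersed hypersurfaces whose singular sets have vanishing $2$-capacity relative to the immersion. Theorem \ref{thm:C} makes that theorem unconditional.
\end{remark}

\subsection{Overview of the proof}

In \cite{KMW26}, branch points are analysed relative to either a tangent plane or a center manifold, depending on their planar frequency. A measure bound has to compare points of both kinds. We therefore work throughout with one function, $w=u_f$. This is the choice made in \cite{SW16} for two-valued graphs, where $C^{1,1/2}$ regularity yields an equation with Lipschitz coefficients. In our setting $u_a$ is only known to be Lipschitz, and so it cannot be used to build an inner variation.

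Instead, on each ball we subtract the smooth solution $m$ of the minimal surface system (modified at large slopes) with the boundary values of $u_a$. The inner variation identity for $u-m$ has no linear term, and $\int|Du_a-Dm|^2\leq C\int|Dw|^4$. This gives approximate variational identities for $w$ in which $m$ no longer appears, so solutions on different balls never have to be glued. Smooth minimal comparison surfaces are used for stationary varifolds in \cite{BDF25}, and the possibility of measuring frequency against one is raised in \cite[Section 1.2]{KMW26}.

The errors in these identities live on a slightly larger ball. A continuity argument shows that they are harmless at all smaller scales, provided that a weak doubling inequality holds at one scale. We find such a scale by an iteration in the spirit of Borel's growth lemma. The frequency computation follows Garofalo--Lin \cite{GL86, GL87}, with a polynomial weight as in \cite{Kuk00}.

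We then follow the scheme of \cite{NV17, DLMSV18}, with two changes. First, we blow up only the scalar function $|w|$, and record the energy in a matrix-valued measure. This is a reduced form of the Young measures of \cite{HS24}, and it means that no energy convergence is needed. Second, an eigenvalue argument bounds the distance of each point of $Z$ from an $(n-2)$-plane by the frequency drop at that point. This replaces the estimate for the spatial variation of the frequency in \cite{DLMSV18}.

\textbf{Organisation of paper:} Section \ref{sec:prelim} derives the identities for $w$, and Section \ref{sec:freq} treats the frequency function. Section \ref{sec:blow} contains the blow-up analysis. Theorem \ref{thm:B} is proved in Section \ref{sec:cover}, and Theorems \ref{thm:A} and \ref{thm:C} in Section \ref{sec:apps}.

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{DLS11} for the calculus of Lipschitz multi-valued functions. The values $u_\nu$ and their derivatives are labelled measurably, $\sum$ denotes the sum over $\nu$, and $|u|^2=\sum|u_\nu|^2$, $|Du|^2=\sum|Du_\nu|^2$. Repeated indices $i,j,l\in\{1,\dotsc,n\}$ and $A,B\in\{1,\dotsc,k\}$ are summed, and $\del_\xi=\xi^l\del_l$. We abbreviate
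$$h:=u_a,\qquad w:=u_f,\qquad\text{so that}\qquad \sum w_\nu=0,\quad\sum Dw_\nu=0.$$
Test functions $\phi$, $\chi$, $\xi$ are Lipschitz and compactly supported, with values in $\R$, $\R^k$, $\R^n$ respectively.

\subsection{Exact identities}

Let $F$ be a smooth function on $\R^{k\times n}$. We call a Lipschitz $Q$-valued function $u$ \emph{$F$-stationary} if, for all test functions,
\begin{align}
\sum\int DF(Du_\nu):D(\phi u_\nu+\chi)&=0,\label{E:outer}\\
\sum\int F(Du_\nu)\dv\xi-DF(Du_\nu):(Du_\nu D\xi)&=0.\label{E:inner}
\end{align}
If $\mathbf{v}(u)$ is stationary, then $u$ is $F_0$-stationary for the area integrand $F_0(p)=\sqrt{\det(I+p^Tp)}$. To see this, use the vector fields $(\phi(x)y+\chi(x),0)$ and $(0,\xi(x))$ in the first variation formula.

\begin{lemma}\label{lemma:subtract}
Let $u$ be $F$-stationary, and let $m$ be a smooth single-valued solution of $\dv DF(Dm)=0$ near $\spt\xi$. Put $q_\nu=Du_\nu-Dm$ and
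$$F_m(x,q):=F(Dm(x)+q)-F(Dm(x))-DF(Dm(x)):q.$$
Then
\begin{equation}\label{E:relative}
\sum\int F_m(x,q_\nu)\dv\xi-D_qF_m(x,q_\nu):(q_\nu D\xi)+D_xF_m(x,q_\nu)\cdot\xi=0.
\end{equation}
\end{lemma}

\begin{proof}
Add \eqref{E:outer}, with $\phi=0$ and $\chi=\del_\xi m$, to \eqref{E:inner}. This gives
$$\sum\int F(Du_\nu)\dv\xi-DF(Du_\nu):(q_\nu D\xi)+DF(Du_\nu):\del_\xi Dm=0.$$
With $T=DF(Dm)$ and $f=Q(h-m)$, the left-hand side exceeds that of \eqref{E:relative} by
$$Q\int\dv(F(Dm)\xi)+\int\del_l(\xi^lT):Df-T:(DfD\xi).$$
The first integral vanishes. For smooth $f$ the second equals $-\int T:D(\del_\xi f)=0$, and so it vanishes for Lipschitz $f$ by mollification.
\end{proof}

A \emph{null form} is a bilinear form $c[q,q']=c^{ij}_{AB}q^A_iq'^B_j$ on $\R^{k\times n}$ whose coefficients are antisymmetric in $(i,j)$ and in $(A,B)$. Such a form is symmetric.

\begin{lemma}\label{lemma:null}
Let $v$ be a Lipschitz $Q$-valued function and $c$ a Lipschitz field of null forms. Then
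\begin{gather}
\sum\int c[D(\phi v_\nu),Dv_\nu]=-\sum\int\phi\,(\del_ic^{ij}_{AB})\,v_\nu^A\del_jv_\nu^B,\label{E:null-1}\\
\Big|\sum\int\tfrac12c[Dv_\nu,Dv_\nu]\dv\xi-c[Dv_\nu D\xi,Dv_\nu]\Big|\leq C(n,k)\int|Dc||\xi||Dv|^2.\label{E:null-2}
\end{gather}
\end{lemma}

\begin{proof}
Put $\vartheta_j^{AB}=\sum v_\nu^A\del_jv_\nu^B$ and $\varpi_{ij}^{AB}=\sum(\del_iv^A_\nu\del_jv^B_\nu-\del_jv^A_\nu\del_iv^B_\nu)$. The current carried by the graph of $v$ has no boundary over the interior of its domain \cite[Theorem 2.1]{DLS15}. Testing this with the wedge product of $y^A\ext y^B$ and a compactly supported $(n-2)$-form in $x$ shows that $\varpi_{ij}=\del_i\vartheta_j-\del_j\vartheta_i$ as distributions. We suppress $A,B$ from now on.

The left-hand side of \eqref{E:null-1} is
$$\int\tfrac12\phi c^{ij}\varpi_{ij}+c^{ij}\vartheta_j\del_i\phi=\int-\del_i(\phi c^{ij})\vartheta_j+c^{ij}\vartheta_j\del_i\phi,$$
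which is the right-hand side. The integral in \eqref{E:null-2} is $\frac14\int c^{ij}\varpi_{ij}\del_l\xi^l-2c^{ij}\varpi_{lj}\del_i\xi^l$. Testing $\del_l\varpi_{ij}+\del_i\varpi_{jl}+\del_j\varpi_{li}=0$ with $c^{ij}\xi^l$ gives
$$\int\varpi_{ij}\del_l(c^{ij}\xi^l)-2\varpi_{lj}\del_i(c^{ij}\xi^l)=0.$$
Expanding the derivatives proves \eqref{E:null-2}.
\end{proof}

Null forms arise from the Hessian of the area integrand. Let $g=I+p^Tp$ and $S=g^{-1}p^Tq$. The first two derivatives of $t\mapsto\log F_0(p+tq)$ at $0$ are $\tr S$ and $\tr(g^{-1}q^T(I-pg^{-1}p^T)q)-\tr S^2$. Also $I-pg^{-1}p^T=(I+pp^T)^{-1}$. Hence for $F=F_0$ we have
\begin{equation}\label{E:hessian}
D^2F(p)[q,q]=a^{ij}(p)\,b_{AB}(p)\,q^A_iq^B_j+c(p)[q,q].
\end{equation}
Here $a=F_0\,g^{-1}$ and $b=(I+pp^T)^{-1}$ are symmetric and positive definite, and $c[q,q]=F_0\,((\tr S)^2-\tr S^2)$ is a null form. All three depend smoothly on $p$.

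\subsection{Normalisation}\label{sec:normal}

Let $u$, $Z$, $z_0$ be as in Theorem \ref{thm:B}, with $z_0=0$. The slopes $D\ell_z$ are bounded, so $Z$ is relatively closed in $\Omega$. Put $\bar p=D\ell_0$ and
$$F_1(q):=F_0(\bar p+q)-F_0(\bar p)-DF_0(\bar p):q-\tfrac12c(\bar p)[q,q].$$
Then $u-\ell_0$ is $F_1$-stationary. Indeed, \eqref{E:inner} follows from Lemma \ref{lemma:subtract} with $m=\ell_0$ and from \eqref{E:null-2}. Identity \eqref{E:outer} follows from the same identity for $u$, from \eqref{E:null-1}, and from the fact that $\int c(\bar p)[Df,D\chi]=0$ for single-valued Lipschitz $f$.

Now replace $u$ by $x\mapsto b(\bar p)^{1/2}(u-\ell_0)(a(\bar p)^{1/2}x)$, and transform $Z$ accordingly. Conditions (G) and \eqref{E:Z} persist with a larger $\Lambda$. The new function is stationary for $F_2(p)=F_1(b(\bar p)^{-1/2}p\,a(\bar p)^{-1/2})=\frac12|p|^2+O(|p|^3)$. The Hessian of $F_2$ has the form \eqref{E:hessian}, with new coefficients satisfying $a(0)=I$, $b(0)=I$, $c(0)=0$. Choose a smooth compactly supported function $\zeta$ on $\R^{k\times n}$, equal to $1$ near $\{|p|\leq1\}$, and set
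$$F(p):=\tfrac12|p|^2+\zeta(p/\delta_*)\big(F_2(p)-\tfrac12|p|^2\big).$$
Then $F=F_2$ near $\{|p|\leq\delta_*\}$, we have $|D^2F-I|\leq C\delta_*$ everywhere, and each derivative of $F$ of order at least two is bounded.

We fix $\delta_*$ so small that $|D^2F-I|\leq\frac12$, that $a(p)$ and $b(p)$ have eigenvalues in $[0.9,1.1]$ for $|p|\leq\delta_*$, and that the following standard estimate holds. Every $W^{1,2}$ weak solution $m$ of $\dv DF(Dm)=0$ in a ball $B_s(x)$ is smooth, and for every $p\in\R^{k\times n}$,
\begin{equation}\label{E:interior}
|Dm(x)-p|+s|D^2m(x)|\leq C\,\Xi,\qquad \Xi^2:=s^{-n}\int_{B_s(x)}|Dm-p|^2.
\end{equation}
Here $C$ depends only on $F$ and an upper bound for $\Xi$. To justify this, note that by difference quotients the columns of $Dm-p$ solve the linear divergence form system with coefficients $D^2F(Dm)$. For small $\delta_*$, comparison with harmonic functions gives an interior $C^{0,1/2}$ estimate for such solutions in terms of their $L^2$ norm. Schauder theory then applies (see \cite[Chapter 5]{GM12}).

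Applying (G) in $B_r(z)$ with $\ell=\ell_z$ and $t=\Lambda r^\alpha$ gives $|Du_\nu(x)-D\ell_z|\leq C|x-z|^{\alpha^2}$, for $z\in Z$ near $0$ and a.e.\ $x$ near $0$. We rename $\alpha^2$ as $\alpha$, and replace $u$ by $R^{-1}u(R\,\cdot)|_{B_1}$ for a small $R$. Thus we may make the following assumptions, where $\eps_0=\eps_0(n,k,Q,F)\in(0,\delta_*)$ will be fixed in the proof of Proposition \ref{prop:doubling}.

\textbf{Assumptions:}
\begin{itemize}
\item[(H1)] $u:B_1\to\A_Q(\R^k)$ is $F$-stationary and satisfies (G), and $|Du_\nu|\leq\eps_0$ a.e.
\item[(H2)] $Z\subset B_1$ is relatively closed. For each $z\in Z$ we have $|w(z)|=0$, and there is $p_z$ with $|p_z|\leq\eps_0$ and $|Du_\nu(x)-p_z|\leq|x-z|^\alpha$ for a.e.\ $x\in B_1$.
\item[(H3)] $0\in Z$, $p_0=0$, and $w$ does not vanish identically on any ball centred at $0$.
\end{itemize}
These remain in force until the end of Section \ref{sec:cover}, and they are preserved by further dilations with $R\leq1$. By (H2), $z\mapsto p_z$ is continuous and
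\begin{equation}\label{E:w-decay}
|w(x)|\leq C|x-z|^{1+\alpha}\qquad\text{for }z\in Z,\ x\in B_1.
\end{equation}
Unless stated otherwise, constants depend only on $n,k,Q,F$.

\subsection{Approximate identities for the average-free part}

Take $\chi=-\phi h$ in \eqref{E:outer}. Since $\sum D(\phi w_\nu)=0$, we get
\begin{equation}\label{E:outer-w}
\sum\int\big(DF(Du_\nu)-DF(Dh)\big):D(\phi w_\nu)=0.
\end{equation}
Replacing $\phi$ by $\phi^2$ and using $|D^2F-I|\leq\frac12$ gives the Caccioppoli inequality
\begin{equation}\label{E:cacc}
\int\phi^2|Dw|^2\leq C\int|D\phi|^2|w|^2.
\end{equation}

\begin{lemma}\label{lemma:compare}
Let $U\Subset B_1$ be open, and let $m$ minimise $\int_UF(Dm)$ in $h+W^{1,2}_0(U;\R^k)$. Then
$$\int_U|Dh-Dm|^2\leq C\int_U|Dw|^4.$$
\end{lemma}

\begin{proof}
The minimiser exists because $F$ is uniformly convex with quadratic growth. By Taylor's theorem and $\sum Dw_\nu=0$, we have $Q^{-1}\sum DF(Du_\nu)=DF(Dh)+O(|Dw|^2)$. By density we may use $\chi=h-m$ both in \eqref{E:outer}, with $\phi=0$, and in the equation for $m$. Hence
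$$\tfrac12\int_U|Dh-Dm|^2\leq\int_U\big(DF(Dh)-DF(Dm)\big):(Dh-Dm)\leq C\int_U|Dw|^2|Dh-Dm|.$$
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

For $z\in Z$ put $a_z=a(p_z)$, $b_z=b(p_z)$, and
$$|y|_z:=|a_z^{-1/2}y|,\qquad U_r(z):=\{x:|x-z|_z<r\},\qquad M_z(r):=\int_{U_r(z)}|w|^2.$$
Then $B_{0.9r}(z)\subset U_r(z)\subset B_{1.1r}(z)$ and $U_r(0)=B_r$.

Given a locally Lipschitz matrix field $\bp$ with $|\bp|\leq\delta_*$, we write $a,b,c$ for the functions $a(\bp(x))$, $b(\bp(x))$, $c(\bp(x))$ of $x$, and set
$$\langle f,f'\rangle:=\sum b_{AB}f^A_\nu f'^B_\nu,\qquad e:=a^{ij}\langle\del_iw,\del_jw\rangle,\qquad e_1:=-\sum(\del_ic^{ij}_{AB})w^A_\nu\del_jw_\nu^B.$$
Thus $e$ is comparable to $|Dw|^2$, and $|e_1|\leq C|D\bp||w||Dw|$.

\begin{prop}\label{prop:identities}
Let $z\in Z$, $\sigma\in(0,1]$ and $U_{(1+\sigma)r}(z)\subset B_1$. Suppose that on this ellipsoid
$$|\bp|\leq\delta_*,\qquad\Lip(\bp)\leq K,\qquad|Du_\nu-\bp|\leq\omega\ \text{ a.e.},$$
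where $\sigma Kr\leq1$ and $\omega\leq\sigma^{n/2}$. Put $\CE:=\sigma^{-3}\omega r^{-2}M_z((1+\sigma)r)$. Then for test functions vanishing outside $U_r(z)$,
\begin{align}
\Big|\int\phi(e+e_1)+a^{ij}\langle w,\del_jw\rangle\del_i\phi\Big|&\leq C\CE\,r\|D\phi\|_\infty,\label{E:approx-outer}\\
\Big|\int e\dv\xi-2a^{ij}\langle\del_jw,\del_lw\rangle\del_i\xi^l\Big|&\leq CK\int|\xi||Dw|^2+C\CE\|D\xi\|_\infty.\label{E:approx-inner}
\end{align}
\end{prop}

\begin{proof}
Normalise so that $r\|D\phi\|_\infty=\|D\xi\|_\infty=1$. Then $|\phi|\leq C$ and $|\xi|\leq Cr$. Let $U=U_{(1+\sigma/2)r}(z)$ and $E=\int_U|Dw|^2$. On $U$ we have $|Dh-\bp|\leq\omega$ and $|Dw|\leq C\omega$. Together with \eqref{E:cacc}, this gives
$$E\leq C\omega^2r^n,\qquad\sigma^{-1}\omega E\leq C\CE.$$

In \eqref{E:outer-w} write $DF(Du_\nu)-DF(Dh)=D^2F(\bp)Dw_\nu+O(\omega|Dw_\nu|)$. The remainder contributes at most $C\omega\int_U(|Dw|^2+r^{-1}|w||Dw|)\leq C\CE$. By \eqref{E:hessian} and \eqref{E:null-1}, the main term is the integral in \eqref{E:approx-outer}. This proves \eqref{E:approx-outer}.

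For \eqref{E:approx-inner}, let $m$ be the minimiser on $U$ from Lemma \ref{lemma:compare}, and put $g=Dh-Dm$. Then
$$\int_U|g|^2\leq C\omega^2E\leq C\omega^4r^n.$$
Let $x\in U_r(z)$ and $s=\sigma r/4$, so that $B_s(x)\subset U$. With $p=\bp(x)$, the quantity $\Xi$ in \eqref{E:interior} satisfies
$$\Xi\leq C(Ks+\omega+\sigma^{-n/2}\omega^2)\leq C(Ks+\omega)\leq C.$$
Hence $|D^2m|\leq C(K+\omega/(\sigma r))$ on $U_r(z)$.

We now apply \eqref{E:relative}, in which $q_\nu=Dw_\nu+g$. Since $D^3F$ is bounded, $|D_xF_m(x,q)|\leq C|D^2m||q|^2$. Using $Kr\leq\sigma^{-1}$, we see that the last term in \eqref{E:relative} is bounded by
$$C\Big(K+\frac{\omega}{\sigma r}\Big)\int|\xi|(|Dw|^2+|g|^2)\leq CK\int|\xi||Dw|^2+C\sigma^{-1}\omega E.$$
For $t\in[0,1]$ we have $|Dm+tq_\nu-\bp|\leq C\omega+|g|$, and so $|D^2F(Dm+tq_\nu)-D^2F(\bp)|\leq C\min\{1,\omega+|g|\}$. Therefore replacing $F_m(x,q)$ by $\frac12D^2F(\bp)[q,q]$ in the first two terms of \eqref{E:relative} costs at most
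$$C\int_U\min\{1,\omega+|g|\}(|Dw|^2+|g|^2)\leq C\int_U\big(\omega|Dw|^2+|Dw|^4+|g|^2\big)\leq C\omega E.$$
The resulting integrand is a quadratic form in $Dw_\nu+g$, the same form for each $\nu$. The mixed terms cancel when we sum over $\nu$, and the terms quadratic in $g$ contribute at most $C\omega^2E$. So
$$\Big|\sum\int\tfrac12D^2F(\bp)[Dw_\nu,Dw_\nu]\dv\xi-D^2F(\bp)[Dw_\nu D\xi,Dw_\nu]\Big|\leq CK\int|\xi||Dw|^2+C\CE.$$
Now insert \eqref{E:hessian} and remove the null form using \eqref{E:null-2}. This proves \eqref{E:approx-inner}.
\end{proof}

\section{Frequency of the Average-Free Part}\label{sec:freq}

\subsection{Approximate monotonicity}

Fix $z\in Z$ and $R>0$ with $U_R(z)\subset B_1$. Let $\bp$ be locally Lipschitz on $U_R(z)$, with $|\bp|\leq\delta_*$ and $\bp(z)=p_z$. In this subsection we omit $z$ from $U_r(z)$ and $M_z(r)$. With $y=x-z$, define
$$\mu:=|y|_z^{-2}\,(a\,a_z^{-1}y)\cdot(a_z^{-1}y)\in[\tfrac12,2],\qquad X:=\mu^{-1}a\,a_z^{-1}y.$$
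For $0<r\leq R$ put $s=|y|_z^2/r^2$, $\phi=(1-s)_+^3$ and $\psi=3(1-s)_+^2$. We define
$$\bH(r):=\int\psi\mu\langle w,w\rangle,\qquad\bD(r):=\frac{r^2}{2}\int\phi(e+e_1),$$
the latter for $r<R$. Both are $C^1$ on $(0,R)$. Where $\bH(r)>0$, the \emph{frequency} and its \emph{defect} are
$$\CN(r):=\frac{\bD(r)}{\bH(r)},\qquad\Delta(r):=\frac1{\bH(r)}\int\psi\mu\,\big\langle\del_Xw-\CN(r)w,\,\del_Xw-\CN(r)w\big\rangle.$$
If $\bp\equiv p_z$, then $\mu=1$, $X=x-z$ and $e_1=0$. A non-constant $\bp$ is needed only in Proposition \ref{prop:doubling}. There it is essential that the smallness required in (b) below is a \emph{power} of $\lambda$.

\begin{theorem}[Approximate Monotonicity]\label{thm:freq}
There is $d=d(n,k,Q,F)\geq1$ such that the following holds. Let $\lambda\in(0,\frac12]$ and $\beta\in(0,1]$, and suppose that:
\begin{enumerate}
\item[(a)] $\Lip(\bp|_{U_r})\leq1/(R-r)$ for $0<r<R$;
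\item[(b)] $|Du_\nu-\bp|\leq\beta\lambda^d(|x-z|_z/R)^\beta$ a.e.\ in $U_R$;
\item[(c)] $M((1-\lambda)R)\geq\lambda M(R)>0$.
\end{enumerate}
Then $\bH>0$ and $r\bH'/\bH\leq\lambda^{-d}$ on $(0,R/2]$. If $\bp\equiv p_z$, then on this interval we also have
\begin{equation}\label{E:freq-const}
0\leq\CN\leq\lambda^{-d},\qquad\Big|\frac{r\bH'}{\bH}-n-2\CN\Big|\leq C\Big(\frac rR\Big)^\beta,\qquad r\CN'\geq\Delta-C\lambda^{-d}\Big(\frac rR\Big)^\beta.
\end{equation}
\end{theorem}

\begin{proof}
\textbf{Step 1: Set-up.} Let $r_*=(1-\lambda/2)R$ and $\sigma=\lambda^{d_1}$. We will choose $d_1\geq4$ first, and then $d\geq nd_1$. No constant $C$ below depends on $d_1$ or $d$. Since $\sigma\leq\lambda/8$, for $r\leq r_*$ we have $(1+2\sigma)r<R$ and $R-(1+\sigma)r\geq(R-r)/2$. So Proposition \ref{prop:identities} applies at radius $r$ with
$$K=\frac2{R-r},\qquad\omega=2\beta\lambda^d(r/R)^\beta.$$
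If $\bp$ is constant we take $K=0$ instead. Put
$$\kappa:=Kr\leq\frac4\lambda,\qquad\eta:=\sigma^{-6}\omega\,\frac{\bH((1+2\sigma)r)}{\bH(r)}.$$
In Steps 2 and 3 we consider a radius $r\leq r_*$ at which $\bH>0$ and $\eta\leq1$. Since $M((1+\sigma)r)\leq C\sigma^{-2}\bH((1+2\sigma)r)$, we have $r^2\CE\leq C\sigma\eta\bH$.

\textbf{Step 2: Derivatives of $\bH$ and $\bD$.} As $a=a_z$ at $z$, on $U_r$ we have $|\mu-1|\leq CK|y|$ and $|D\mu|\leq CK$. Hence $DX=I+O(\kappa)$ and $\dv(\mu X)=n+O(\kappa)$. Direct computation gives
$$a\,D\phi=-2r^{-2}\psi\mu X,\qquad\del_X\phi=-r\del_r\phi=-2s\psi,\qquad\del_X\psi=-r\del_r\psi.$$
Introduce
$$\bI:=\int\psi\mu\langle w,\del_Xw\rangle,\quad\bG:=\int\psi\mu\langle\del_Xw,\del_Xw\rangle,\quad\bD_0:=\frac{r^2}2\int\phi e,\quad\bJ:=r^2\int\psi e.$$
Integrating by parts in $r\bH'=-\int(\mu X\cdot D\psi)\langle w,w\rangle$ gives
\begin{equation}\label{E:H-prime}
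r\bH'=n\bH+2\bI+O(\kappa\bH).
\end{equation}
Inequality \eqref{E:approx-outer}, multiplied by $r^2/2$, gives
\begin{equation}\label{E:D-I}
\bD=\bI+O(\eta\bH).
\end{equation}
In \eqref{E:approx-inner} take $\xi=\phi X$, for which $\|D\xi\|_\infty\leq C(1+\kappa)\leq C/\sigma$. Multiplying by $r^2/2$, we obtain
\begin{equation}\label{E:rellich}
r^2\int s\psi e=(n-2)\bD_0+2\bG+O(\kappa\bD_0+\eta\bH).
\end{equation}
Since $(1-s)\psi=3\phi$, the left-hand side equals $\bJ-6\bD_0$. In particular $6\bD_0\leq\bJ$. By Cauchy--Schwarz,
\begin{equation}\label{E:e1}
|\bD-\bD_0|\leq C\kappa(\bH\bD_0)^{1/2},\qquad r^2\int\psi|e_1|\leq C\kappa(\bH\bJ)^{1/2}.
\end{equation}
Now $r\bD'=2\bD+r^2\int s\psi(e+e_1)$. Therefore
\begin{equation}\label{E:D-prime}
r\bD'=n\bD+2\bG+O\big(\kappa\bD_0+\kappa(\bH\bJ)^{1/2}+\eta\bH\big).
\end{equation}

\textbf{Step 3: The differential inequality.} By \eqref{E:e1}, $\bD_0\leq2\bD+C\kappa^2\bH$, and so $\CN\geq-C\kappa^2$. We can thus fix $C_1$ such that $\hN:=\CN+C_1\lambda^{-2}$ satisfies
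$$|\CN|+1+\kappa^2\leq\hN,\qquad\bD_0/\bH\leq C\hN.$$
Expanding $\Delta$ and using \eqref{E:D-I} gives
$$\frac{\bG}{\bH}=\Delta+2\CN\frac{\bI}{\bH}-\CN^2=\Delta+\CN^2+O(\eta\hN).$$
With \eqref{E:rellich}, this yields $\bJ/\bH\leq C(\Delta+\hN^2)$. Combining \eqref{E:H-prime}, \eqref{E:D-I} and \eqref{E:D-prime}, we find
$$r\CN'=\frac{r\bD'}{\bH}-\CN\frac{r\bH'}{\bH}=2\Delta+O\big((\kappa+\eta)\hN+\kappa\Delta^{1/2}\big).$$
We absorb the last term using Young's inequality and $\kappa^2\leq\kappa\hN$. Thus
\begin{equation}\label{E:ode}
r\hN'\geq\Delta-C(\kappa+\eta)\hN,\qquad\frac{r\bH'}{\bH}=n+2\CN+O(\kappa+\eta)\leq C\hN.
\end{equation}

\textbf{Step 4: The initial radius.} For $r=r_*$ we have $\psi\geq\lambda^2/4$ on $U_{(1-\lambda)R}$. So (c) gives $\bH(r_*)\geq C^{-1}\lambda^3M(R)>0$. Also $\bH\leq CM(R)$ on $(0,R]$, and $\bD_0(r_*)\leq CM(R)$ by \eqref{E:cacc} with test function $\phi^{1/2}$. Hence, for some constant $C_0\geq1$,
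\begin{equation}\label{E:start}
\sup_{(0,R]}\bH\leq C_0\lambda^{-3}\bH(r_*),\qquad\hN(r_*)\leq C_0\lambda^{-3}.
\end{equation}

\textbf{Step 5: Continuity argument.} Let $\underline r$ be the infimum of those $r\in(0,r_*]$ such that
\begin{equation}\label{E:boot}
\bH(t)>0\quad\text{and}\quad\bH((1+2\sigma)t)\leq10C_0\lambda^{-3}\bH(t)\qquad\text{for all }t\in[r,r_*].
\end{equation}
By \eqref{E:start}, $\underline r<r_*$. Whatever the value of $d_1$, we can choose $d$ so large that $20C_0\lambda^{d-6d_1-3}\leq1$ for all $\lambda\leq\frac12$. Then $\eta(r)\leq\beta(r/R)^\beta\leq1$ on $(\underline r,r_*]$, and
$$\int_{\underline r}^{r_*}(\kappa+\eta)\frac{\ext r}r\leq2\log(2/\lambda)+1.$$
Integrating \eqref{E:ode} from $r$ to $r_*$ and using \eqref{E:start}, we see that $\hN$ and $r\bH'/\bH$ are at most $\lambda^{-C_2}$ on $(\underline r,r_*]$. Here $C_2$ is independent of $d_1$ and $d$. We now fix $d_1=\max\{4,C_2\}$, so that $r\bH'/\bH\leq1/\sigma$ on this interval.

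It follows that, for $t\in(\underline r,r_*]$,
$$\bH(t)\geq(t/r_*)^{1/\sigma}\bH(r_*),\qquad\bH(\min\{(1+2\sigma)t,r_*\})\leq(1+2\sigma)^{1/\sigma}\bH(t)\leq8\bH(t).$$
By \eqref{E:start}, $\bH((1+2\sigma)t)\leq8C_0\lambda^{-3}\bH(t)$. If $\underline r>0$, continuity would therefore extend \eqref{E:boot} below $\underline r$. So $\underline r=0$, which proves the first assertion. If $\bp$ is constant, then $\kappa=0$ and $\bD=\bD_0\geq0$, and \eqref{E:freq-const} follows from \eqref{E:ode}.
\end{proof}

\subsection{Finite order of vanishing}

We next show that $w$ cannot vanish to infinite order at $0$. In \cite{KMW26} this kind of information comes from the center manifold. From here on, constants may also depend on $\alpha$ and $\Lambda$.

\begin{prop}\label{prop:doubling}
There is $\Gamma<\infty$, depending on $u$, such that $M_0(2r)\leq\Gamma M_0(r)$ for all sufficiently small $r$.
\end{prop}

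\begin{proof}
Fix $\gamma>0$ with $\gamma d<\alpha/(16n+32)$, where $d$ is as in Theorem \ref{thm:freq}. In particular $\gamma<1/(8n+16)$.

\textbf{Step 1: Choice of scale.} Given a small $R_0>0$, define inductively
$$E_j:=R_0^{-n-2}M_0(R_j),\qquad R_{j+1}:=(1-E_j^\gamma)R_j.$$
By (H3) and \eqref{E:w-decay}, $0<E_j\leq E_0\leq CR_0^{2\alpha}$. We may assume that $\sum_{j\geq0}(2^{-j}E_0)^\gamma\leq\frac12$. If $E_{j+1}<E_j/2$ for every $j$, then $R_j\geq R_0/2$ for every $j$ and $E_j\to0$. This gives $M_0(R_0/2)=0$, contrary to (H3). So there is a first $j$ with $E_{j+1}\geq E_j/2$, and for this $j$ we have $R_j\geq R_0/2$.

Put $E=E_j$, and dilate so that $R_j$ becomes $1$. With $\lambda:=E^\gamma$ and $s:=E^{1/(4n+8)}$, we now have
\begin{equation}\label{E:scale}
0<M_0(1)\leq2^{n+2}E,\qquad M_0(1-\lambda)\geq\tfrac12M_0(1),\qquad s^{1/2}\leq\lambda.
\end{equation}
By the choice of $R_0$, we can make $E$ as small as we wish. In particular we may assume $s\leq\lambda/8$.

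\textbf{Step 2: Approximation of the gradient.} Let $m$ be the minimiser from Lemma \ref{lemma:compare} on $B':=B_{1-\lambda/4}$. By that lemma, the bound $|Dw|\leq C$, inequality \eqref{E:cacc} and the Poincar\'e inequality,
$$\int_{B'}|Dh-Dm|^2+|h-m|^2\leq C\lambda^{-2}E.$$
For $x\in B'':=B_{1-3\lambda/8}$, apply \eqref{E:interior} with $p=0$ on the ball of radius $\dist(x,\del B')\geq\lambda/8$. Since $\lambda^{-n-2}E\leq E^{7/8}\leq\eps_0^2$ for small $E$, we get
\begin{equation}\label{E:m-bounds}
|Dm(x)|+\dist(x,\del B')|D^2m(x)|\leq C\eps_0\qquad\text{on }B''.
\end{equation}
Thus $f:=\max_\nu|u_\nu-m|$ has $\Lip(f)\leq C$ on $B''$. Also $\int_{B''}f^2\leq C\lambda^{-2}E\leq CE^{1/2}=Cs^{2(n+2)}$. These two bounds imply $f\leq Cs^2$ on $B''$.

Let $R:=1-\lambda/2$ and $x\in B_R$, and let $\ell$ be the first order Taylor polynomial of $m$ at $x$. On $B_s(x)\subset B''$ we have
$$|u_\nu-\ell|\leq Cs^2/\lambda\leq Cs^{3/2},\qquad|Dm-D\ell|\leq Cs/\lambda\leq Cs^{1/2}.$$
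Applying (G) with $r=s$ and $t=Cs^{1/2}$, for each such $x$, gives
\begin{equation}\label{E:grad-close}
|Du_\nu-Dm|\leq Cs^{\alpha/2}\qquad\text{a.e.\ in }B_R.
\end{equation}

\textbf{Step 3: Conclusion.} Let $\bp:=Dm-Dm(0)$ on $B_R$, so that $\bp(0)=p_0=0$. We fix $\eps_0$ so small that \eqref{E:m-bounds} gives $|\bp|\leq\delta_*$ and hypothesis (a) of Theorem \ref{thm:freq}. Estimate \eqref{E:m-bounds} also gives $|\bp(x)|\leq C|x|$. Since $|Du_\nu(x)|\leq|x|^\alpha$, \eqref{E:grad-close} implies $|Dm(0)|\leq Cs^{\alpha/2}$. Hence
$$|Du_\nu-\bp|\leq C\min\{s^{\alpha/2},|x|^\alpha\}\leq Cs^{\alpha/4}|x|^{\alpha/2}=CE^{\alpha/(16n+32)}|x|^{\alpha/2}.$$
By the choice of $\gamma$, hypothesis (b) holds for small $E$, with $\beta=\alpha/2$ and with $\lambda/2$ in place of $\lambda$. So does hypothesis (c), by \eqref{E:scale} and the inequality $(1-\lambda/2)R\geq1-\lambda$.

Theorem \ref{thm:freq} now bounds $r\bH'/\bH$ from above for all small $r$. Therefore
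$$M_0(2r)\leq C\bH(4r)\leq C'\bH(r)\leq CC'M_0(r),$$
where $C'$ depends on $u$ but not on $r$.
\end{proof}

From now on we take $\bp\equiv p_z$ at each $z\in Z$, and write $\bH_z$, $\CN_z$, $\Delta_z$ for the resulting quantities. Constants may now depend on $u$, but never on the base point or the radius.

\begin{corollary}\label{cor:theta}
There are $\rho_0,r_0>0$ and $C_3,C<\infty$ such that, for $z\in Z_*:=Z\cap\overline B_{\rho_0}$ and $0<r\leq r_0$, the continuous function $\theta(z,r):=\CN_z(r)+C_3r^\alpha$ satisfies
\begin{equation}\label{E:theta}
r\del_r\theta\geq\Delta_z(r)+r^\alpha,\qquad1+\alpha\leq\theta\leq C,\qquad\Big|\frac{r\bH_z'(r)}{\bH_z(r)}-n-2\theta\Big|\leq Cr^\alpha.
\end{equation}
Moreover,
\begin{equation}\label{E:growth}
C^{-1}t^{n+2+2\alpha}\leq\frac{\bH_z(tr)}{\bH_z(r)}\leq Ct^C\qquad\text{for }1\leq t\leq r_0/r.
\end{equation}
\end{corollary}

\begin{proof}
Let $\lambda=\min\{\frac12,\Gamma^{-3}\}$. For $z\in Z\cap\overline B_{R/8}$ we have $B_{R/4}\subset U_{R/2}(z)$ and $U_R(z)\subset B_{2R}$. So for small $R$, Proposition \ref{prop:doubling} gives hypothesis (c) of Theorem \ref{thm:freq} at $z$. By (H2), hypothesis (b) holds with $\beta=\alpha$ once $(2R)^\alpha\leq\alpha\lambda^d$. Fix such an $R$, and put $\rho_0=R/8$, $r_0=R/2$.

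For large $C_3$, \eqref{E:freq-const} gives all of \eqref{E:theta} except the lower bound on $\theta$. If that bound failed, monotonicity would give $\theta_0<1+\alpha$ with $r\bH_z'/\bH_z\leq n+2\theta_0$ for all small $r$. Then $r^{-n-2\theta_0}\bH_z(r)$ would stay bounded away from $0$ as $r\to0$, contradicting \eqref{E:w-decay}. Finally, \eqref{E:growth} follows by integrating \eqref{E:theta}.
\end{proof}

\section{Blow-Ups and Frequency Pinching}\label{sec:blow}

\subsection{Scalar blow-ups}

For a scalar function $v$ let $H_v(t):=\int3(1-|y|^2/t^2)_+^2v^2\,\ext y$. For $x\in Z_*$ and $r\leq r_0$, define on $B_{r_0/r}$
$$\Phi_{x,r}(y):=x+ra_x^{1/2}y,\qquad w_{x,r}:=c_{x,r}\,b_x^{1/2}\,w\circ\Phi_{x,r},\qquad v_{x,r}:=|w_{x,r}|,$$
where $c_{x,r}>0$ is chosen so that $H_{v_{x,r}}(1)=1$. Then $H_{v_{x,r}}(t)=\bH_x(tr)/\bH_x(r)$. By \eqref{E:growth} and \eqref{E:cacc},
\begin{equation}\label{E:bounded}
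\int_{B_t}|w_{x,r}|^2+|Dw_{x,r}|^2\leq Ct^C\qquad\text{for }1\leq t\leq r_0/(4r).
\end{equation}
At almost every point, for all $\zeta\in\R^n$ and $N\in\R$,
\begin{equation}\label{E:kato}
|\del_\zeta v_{x,r}-Nv_{x,r}|\leq|\del_\zeta w_{x,r}-Nw_{x,r}|.
\end{equation}
This is the Cauchy--Schwarz inequality where $v_{x,r}>0$, and $Dv_{x,r}=0$ a.e.\ on the remaining set.

A \emph{blow-up} is a limit $v$ in $L^2_{\mathrm{loc}}(\R^n)$ of a sequence $v_{x_j,r_j}$ with $x_j\in Z_*$ and $r_j\to0$. By \eqref{E:bounded} and \eqref{E:kato}, every such sequence has a subsequence converging to a blow-up, and the convergence is also weak in $W^{1,2}_{\mathrm{loc}}$. Blow-ups have the following properties.
\begin{itemize}
\item[(B1)] We have $H_v(1)=1$, $H_v(t)\leq Ct^C$ for $t\geq1$, and $0<H_v(t)\leq Ct^{n+2+2\alpha}$ for $t\leq1$.
\item[(B2)] For each $t>0$, $n+2\theta(x_j,tr_j)\to tH_v'(t)/H_v(t)$.
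\item[(B3)] For each $s>0$, a positive multiple $v^s$ of $v(s\,\cdot)$ is a blow-up. Every sequence of blow-ups has a subsequence converging to a blow-up, in $L^2_{\mathrm{loc}}$ and weakly in $W^{1,2}_{\mathrm{loc}}$.
\end{itemize}
Property (B1) follows from \eqref{E:growth}. Property (B2) follows from \eqref{E:theta}, since $H_v(t)$ and $H'_v(t)$ are continuous under $L^2_{\mathrm{loc}}$ convergence. For (B3), use the radii $sr_j$, and then \eqref{E:bounded} with a diagonal argument.

The next lemma plays the role of the classification of homogeneous blow-ups with $(n-1)$-dimensional spine in \cite[Appendix B]{KMW26}. We assume neither homogeneity nor any invariance of $w$ itself.

\begin{lemma}\label{lemma:1d}
No blow-up is invariant under translations along an $(n-1)$-dimensional subspace.
\end{lemma}

\begin{proof}
Suppose that $v=\lim v_{x_j,r_j}$ depends only on $y_1$, in suitable orthonormal coordinates $y=(y_1,y')$. Write $w^j=w_{x_j,r_j}$. After passing to a subsequence, the measures $\sum\del_iw^j_\nu\cdot\del_lw^j_\nu\,\ext y$ converge weakly to Radon measures $\bM_{il}$. The matrix $\bM$ is positive semidefinite, and $\bM_{11}\geq(\del_1v)^2\ext y$ by \eqref{E:kato} and lower semicontinuity.

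For fixed $t$, apply Proposition \ref{prop:identities} at $x_j$ with radius $tr_j$, and with $\bp\equiv p_{x_j}$, $K=0$, $\sigma=1$ and $\omega=C(tr_j)^\alpha$. After the change of variables $\Phi_{x_j,r_j}$ the coefficients become Euclidean, and by \eqref{E:bounded} the errors tend to $0$. Hence, as distributions on $\R^n$,
\begin{equation}\label{E:limit}
2\tr\bM=\del_i\del_i(v^2),\qquad\del_l(\tr\bM)=2\del_i\bM_{il}.
\end{equation}
Regard $f=v^2$ as a function on $\R$. By the first equation, $f$ is convex and $\tr\bM=\mathfrak m\otimes\ext y'$, where $\mathfrak m=f''/2$. By (B1), $\int_{-t}^tf\leq Ct^{3+2\alpha}$ for small $t$. Therefore $f(0)=0$ and
\begin{equation}\label{E:m-decay}
\mathfrak m((-t,t))\leq Ct^{-2}\int_{-2t}^{2t}f\leq Ct^{1+2\alpha}.
\end{equation}

We now average $\bM_{11}$ in $y'$. Fix a non-negative $\zeta\in C_c^\infty(\R^{n-1})$ with integral $1$, and let $\zeta_L(y')=L^{1-n}\zeta(y'/L)$. The measures $\phi\mapsto\int\phi(y_1)\zeta_L(y')\,\ext\bM_{11}$ on $\R$ lie between $(v')^2\ext y_1$ and $\mathfrak m$. Let $\mathfrak m_1$ be a weak limit of them as $L\to\infty$.

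Test the second equation in \eqref{E:limit}, for $l=1$, with $\phi(y_1)\zeta_L(y')$. Since $|\bM_{i1}|\leq\mathfrak m\otimes\ext y'$, the terms with $i\geq2$ are $O(1/L)$. So $(\mathfrak m-2\mathfrak m_1)'=0$, and $\mathfrak m-2\mathfrak m_1$ is a constant multiple of Lebesgue measure. As $|\mathfrak m-2\mathfrak m_1|\leq\mathfrak m$, \eqref{E:m-decay} shows that the constant is $0$. Thus on $\{f>0\}$,
$$f''=4\mathfrak m_1\geq4(v')^2=(f')^2/f.$$
This says that $\log f$ is convex on each component of $\{f>0\}$. Since $f\not\equiv0$ and $f(0)=0$, some component has a finite endpoint, at which $\log f\to-\infty$. This is impossible for a convex function.
\end{proof}

\subsection{Consequences of a small frequency drop}

\begin{lemma}\label{lemma:defect}
Let $T\geq2$ and $32Tr\leq r_0$. Let $x,z\in Z_*$ with $|x-z|<r$, and put $\zeta=\Phi_{x,r}^{-1}(z)\in B_2$. Then for some $t\in[4Tr,8Tr]$,
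$$\int_{B_T}\big|(y-\zeta)\cdot Dv_{x,r}-\CN_z(t)v_{x,r}\big|^2\,\ext y\leq C(T)\big(\theta(z,8Tr)-\theta(z,r)\big).$$
\end{lemma}

\begin{proof}
By \eqref{E:theta} we can choose $t\in[4Tr,8Tr]$ with $\Delta_z(t)\log2\leq\theta(z,8Tr)-\theta(z,r)$. We have $\Phi_{x,r}(B_T)=U_{Tr}(x)\subset U_{2Tr}(z)$, and on this set the weight $\psi$ in $\Delta_z(t)$ is at least $1$. By \eqref{E:kato} and a change of variables, the integral is therefore at most $C\Delta_z(t)\bH_z(t)/\bH_x(r)$. Finally $U_t(z)\subset U_{16Tr}(x)$, so $\bH_z(t)\leq C\bH_x(32Tr)\leq C(T)\bH_x(r)$ by \eqref{E:growth}.
\end{proof}

\begin{prop}[Pointwise Flatness]\label{prop:flat}
There are $T\geq2$, $r_1\in(0,r_0/(32T)]$ and $C<\infty$ with the following property. Put
$$W(z,r):=\theta(z,8Tr)-\theta(z,r).$$
For every $x\in Z_*$ and $r\leq r_1$ there is an affine $(n-2)$-plane $L$ such that
$$\dist^2(z,L)\leq Cr^2\,W(z,r)\qquad\text{for all }z\in Z_*\cap B_r(x).$$
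\end{prop}

\begin{proof}
Consider the non-negative quadratic form
$$\mathcal Q(s,\zeta,N):=\int_{B_T}\big|(sy-\zeta)\cdot Dv_{x,r}-Nv_{x,r}\big|^2\,\ext y$$
on $\R\times\R^n\times\R$. We claim that, for suitable $T$, $r_1$ and $c_0>0$, its $n$-th smallest eigenvalue is at least $c_0$ whenever $x\in Z_*$ and $r\leq r_1$.

If not, there are $T_j\to\infty$, $r_j\leq r_0/(32T_j)$ and $x_j\in Z_*$ for which this eigenvalue tends to $0$. Pass to limits of the functions $v_{x_j,r_j}$ and of the first $n$ orthonormal eigenvectors. We obtain a blow-up $v$ and an $n$-dimensional space of triples $(s,\zeta,N)$ with
$$(sy-\zeta)\cdot Dv=Nv\qquad\text{on }\R^n.$$
The triples with $s=0$ form a subspace of dimension at least $n-1$. For each of them, $v(y+t\zeta)=\exp(-Nt)v(y)$ for all $t\in\R$. As $v$ is non-zero and has polynomial growth by (B1), this forces $N=0$. So $v$ is invariant along an $(n-1)$-dimensional subspace, contradicting Lemma \ref{lemma:1d}. This proves the claim.

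Hence $\mathcal Q\geq c_0\dist^2(\cdot,\mathcal K)$, where $\mathcal K$ is the span of the first $n-1$ eigenvectors. Let $\mathcal K'\subset\R\times\R^n$ be the image of $\mathcal K$ under the projection which forgets $N$. By Lemma \ref{lemma:defect}, for $z\in Z_*\cap B_r(x)$ and $\zeta=\Phi_{x,r}^{-1}(z)$,
$$\dist^2((1,\zeta),\mathcal K')\leq CW(z,r).$$
It remains to find an affine subspace $L'\subset\R^n$ of dimension at most $n-2$ with
\begin{equation}\label{E:slice}
\dist(\zeta,L')\leq6\dist((1,\zeta),\mathcal K')\qquad\text{for all }\zeta\in B_2.
\end{equation}
Any $(n-2)$-plane $L$ containing $\Phi_{x,r}(L')$ then has the required property.

If $\dist((1,\zeta),\mathcal K')\geq\frac12$ for all $\zeta\in B_2$, take $L'=\{0\}$. Otherwise $\mathcal K'$ contains a point $(1,\zeta_1)$ with $|\zeta_1|\leq5$. In this case take $L'=\{\zeta:(1,\zeta)\in\mathcal K'\}$, which has dimension $\dim\mathcal K'-1\leq n-2$. If $(s,\zeta')$ is the point of $\mathcal K'$ nearest to $(1,\zeta)$, then $\zeta'+(1-s)\zeta_1\in L'$. This gives \eqref{E:slice}.
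\end{proof}

We fix $T$, $r_1$ and $W$ from now on. We call points $z_0,\dotsc,z_{n-2}$ \emph{$s$-independent} if, for each $i\geq1$, the point $z_i$ is at distance at least $s$ from the affine span of $z_0,\dotsc,z_{i-1}$.

\begin{prop}[Cone Splitting]\label{prop:split}
Given $\rho,\eta\in(0,1)$, there is $\delta>0$ such that the following holds. Let $x\in Z_*$, $r\leq r_1$ and $\bar\theta\in\R$. Suppose that $z_0,\dotsc,z_{n-2}\in Z_*\cap B_r(x)$ are $\rho r$-independent, and that
$$\bar\theta-\delta\leq\theta(z_i,r)\leq\theta(z_i,8Tr)\leq\bar\theta\qquad\text{for all }i.$$
Then $x$ is within distance $\eta r$ of the affine span of the $z_i$, and $\theta(x,\rho r)\geq\bar\theta-\eta$.
\end{prop}

\begin{proof}
Suppose that there are counterexamples $x_j$, $r_j$, $\bar\theta_j$, $z_i^j$ with $\delta_j\to0$. By \eqref{E:theta}, $r_j^\alpha\leq W(z_0^j,r_j)\leq\delta_j$, so $r_j\to0$. Also $\bar\theta_j$ is bounded. Pass to a subsequence along which $\bar\theta_j\to\bar\theta$, $v_{x_j,r_j}\to v$ and $\Phi_{x_j,r_j}^{-1}(z^j_i)\to\zeta_i$. The points $\zeta_i$ span an affine $(n-2)$-plane $L$. Lemma \ref{lemma:defect} gives
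\begin{equation}\label{E:homog}
(y-\zeta)\cdot Dv=\bar\theta v\qquad\text{on }B_2
\end{equation}
for $\zeta=\zeta_0,\dotsc,\zeta_{n-2}$. Taking affine combinations, it holds for every $\zeta\in L$.

We claim that $0\in L$. By \eqref{E:homog}, the blow-ups $v^s$ of (B3) satisfy $(sy-\zeta)\cdot Dv^s=s\bar\theta v^s$ on $B_{2/s}$. A subsequential limit as $s\to0$ is a blow-up $v^0$ with $\zeta\cdot Dv^0=0$ on $\R^n$ for all $\zeta\in L$. If $0\notin L$, the linear span of $L$ has dimension $n-1$, and this contradicts Lemma \ref{lemma:1d}.

So $0\in L$, and \eqref{E:homog} shows that $v$ is homogeneous of degree $\bar\theta$ on $B_2$. Hence $H_v(t)=t^{n+2\bar\theta}$ for $t\leq2$, and (B2) gives $\theta(x_j,\rho r_j)\to\bar\theta$. Thus both conclusions hold for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B} when $n=2$]
Take $\rho=\eta=\frac14$ in Proposition \ref{prop:split}. Since $\theta(0,\cdot)$ is monotone and bounded, $W(0,r)\leq\delta$ for all small $r$. Suppose that $x\in Z_*\setminus\{0\}$ is sufficiently close to $0$. Apply the proposition with $r=2|x|$, $z_0=0$ and $\bar\theta=\theta(0,8Tr)$. It gives $|x|\leq|x|/2$, which is absurd. So $0$ is isolated in $Z$. This proves (iii), and hence also (i) and (ii).
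\end{proof}

\section{Minkowski Bound and Rectifiability}\label{sec:cover}

In this section $n\geq3$. For a finite Borel measure $\mu$ on $\R^n$, let
$$\beta_\mu^2(x,s):=\inf_Ls^{-n}\int_{B_s(x)}\dist^2(z,L)\,\ext\mu(z),$$
where the infimum is over affine $(n-2)$-planes. If $\mu$ is supported in $Z_*$, Proposition \ref{prop:flat} gives
\begin{equation}\label{E:beta}
\beta^2_\mu(x,s)\leq Cs^{2-n}\int_{B_s(x)}W(z,s)\,\ext\mu(z)\qquad\text{for }x\in Z_*,\ s\leq r_1.
\end{equation}
The monotonicity of $\theta$ gives
\begin{equation}\label{E:telescope}
\int_{s_0}^rW(z,s)\frac{\ext s}s\leq\log(8T)\big(\theta(z,8Tr)-\theta(z,s_0)\big)\qquad\text{for }0<s_0\leq r\leq r_1.
\end{equation}
We use the following two results.

\begin{theorem}[{Naber--Valtorta \cite[Theorem 3.4]{NV17}}]\label{thm:NV}
There are $\delta_{\mathrm R},C_{\mathrm R}>0$, depending only on $n$, with the following property. Let $B_{s_i}(z_i)\subset B_{2t}(y)$ be disjoint balls with centres in $B_t(y)$, and let $\mu=\sum_is_i^{n-2}\delta_{z_i}$. If
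$$\int_{B_r(x)}\int_0^r\beta_\mu^2(x',s)\frac{\ext s}s\,\ext\mu(x')<\delta_{\mathrm R}r^{n-2}\qquad\text{for all }x\in\R^n,\ 0<r\leq2t,$$
then $\sum_is_i^{n-2}\leq C_{\mathrm R}t^{n-2}$.
\end{theorem}

\begin{theorem}[{Azzam--Tolsa \cite{AT15}}]\label{thm:AT}
Let $S\subset\R^n$ be a Borel set with $\CH^{n-2}(S)<\infty$, and let $\mu=\CH^{n-2}\res S$. If $\int_0^1\beta_\mu^2(x,s)\frac{\ext s}s<\infty$ for $\mu$-a.e.\ $x$, then $S$ is countably $(n-2)$-rectifiable.
\end{theorem}

Put $r_2=r_1/2$. The next lemma is the usual induction on scales from \cite{NV17, DLMSV18}.

\begin{lemma}[Packing]\label{lemma:packing}
There is $\eta_0\in(0,1)$ such that the following holds. Let $R\leq r_2$, and let $B_{s_i}(z_i)$ be finitely many disjoint balls with $z_i\in Z_*\cap B_R(x_0)$ and $s_i\leq R$. If $\theta(z_i,16TR)-\theta(z_i,s_i)\leq\eta_0$ for all $i$, then $\sum_is_i^{n-2}\leq C_{\mathrm R}R^{n-2}$.
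\end{lemma}

\begin{proof}
Let $\mu_t=\sum_{s_i\leq t}s_i^{n-2}\delta_{z_i}$, and call the numbers $2^{-j}R$, $j\geq0$, dyadic. We prove that
\begin{equation}\label{E:induct}
\mu_t(B_t(y))\leq C_{\mathrm R}t^{n-2}\qquad\text{for all }y\in\R^n
\end{equation}
for every dyadic $t$. The case $t=R$ is the lemma. For small $t$ we have $\mu_t=0$. So fix a dyadic $t$, and assume \eqref{E:induct} at all smaller dyadic scales.

We first note the rough bound
\begin{equation}\label{E:rough}
\mu_s(B_s(z))\leq C(n)s^{n-2}\qquad\text{for all }z\in\R^n,\ s\leq4t.
\end{equation}
Indeed, let $s'\geq s/8$ be the largest dyadic number not exceeding $\min\{s,t/2\}$. The induction hypothesis controls $\mu_{s'}(B_s(z))$. By disjointness, at most $C(n)$ of the balls with $s'<s_i\leq s$ have their centres in $B_s(z)$.

Fix $y$, and let $\mu=\mu_t\res B_t(y)$. If $\beta_\mu(z_i,s)\neq0$, then $B_s(z_i)$ contains at least two centres. By disjointness, every centre $z_j\in B_s(z_i)$, including $z_i$, then has $s_j<s$. So for $r\leq2t$, \eqref{E:beta}, Fubini's theorem and \eqref{E:rough} give
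\begin{align*}
\int_{B_r(x)}\int_0^r\beta^2_\mu(x',s)\frac{\ext s}s\,\ext\mu(x')&\leq C\int_0^rs^{2-n}\int_{B_r(x)}\int_{B_s(x')}W(z,s)\,\ext\mu_s(z)\,\ext\mu_s(x')\frac{\ext s}s\\
&\leq C\int_0^r\int_{B_{2r}(x)}W(z,s)\,\ext\mu_s(z)\frac{\ext s}s.
\end{align*}
The atom at $z_i$ contributes to the last integral only when $s\geq s_i$. By \eqref{E:telescope} and \eqref{E:rough}, the right-hand side is therefore at most $C\eta_0\,\mu_{2r}(B_{2r}(x))\leq C\eta_0r^{n-2}$. For small $\eta_0$, Theorem \ref{thm:NV} gives \eqref{E:induct}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B} when $n\geq3$]
\textbf{Step 1: Set-up.} Let $\rho\in(0,1/(16T)]$ be a constant, to be chosen depending only on $n$ and $T$. Let $\delta$ be given by Proposition \ref{prop:split} for the parameters $\rho/2$ and $\eta_0$. Fix $\tau\in(0,r_2]$, and let $\mathcal R=\{\tau\rho^{-j}:j\geq0\}\cap(0,r_2]$.

For $\bar\theta\in\R$, let $K(\bar\theta)$ be the least constant such that
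$$\#S\leq K(\bar\theta)(R/\tau)^{n-2}$$
whenever $R\in\mathcal R$ and $S\subset Z_*$ is a $\tau$-separated set, contained in a ball of radius $R$, on which $\theta(\cdot,16TR)\leq\bar\theta$. This constant is finite because $\tau$ is fixed, and $K(\bar\theta)=0$ for $\bar\theta<1$. We will show that
\begin{equation}\label{E:recursion}
K(\bar\theta)\leq C\big(1+K(\bar\theta-\delta)\big),
\end{equation}
with $C$ independent of $\tau$ and $\bar\theta$.

\textbf{Step 2: Stopping radii.} Let $S$ and $R$ be as in the definition of $K(\bar\theta)$. For $z\in S$ and $r\in\mathcal R$ with $r\leq R$, put
$$S(z,r):=\{z'\in S\cap B_r(z):\theta(z',r)\geq\bar\theta-\delta\}.$$
Call $(z,r)$ \emph{thin} if $S(z,r)$ lies in the $\rho r$-neighbourhood of an affine $(n-3)$-plane. Let $s(z)$ be the largest $r\in\mathcal R$, $r\leq R$, such that $r=\tau$ or $(z,r)$ is thin.

If $s(z)<R$, then $(z,r)$ is not thin for $r=s(z)/\rho$. So $S(z,r)$ contains $n-1$ points which are $\rho r$-independent. Proposition \ref{prop:split} then gives
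\begin{equation}\label{E:no-drop}
\theta(z,s(z)/2)\geq\bar\theta-\eta_0.
\end{equation}
Choose $z_1,z_2,\dotsc\in S$ successively, so that $s_i:=s(z_i)$ is maximal among the points of $S$ outside $\bigcup_{j<i}B_{s_j}(z_j)$. The balls $B_{s_i}(z_i)$ cover $S$, and the balls $B_{s_i/2}(z_i)$ are disjoint. At most $C(n)$ of them have $s_i=R$. By \eqref{E:no-drop}, Lemma \ref{lemma:packing} applies to the remaining balls $B_{s_i/2}(z_i)$. Hence
\begin{equation}\label{E:sum}
\sum_is_i^{n-2}\leq C(n)R^{n-2}.
\end{equation}

\textbf{Step 3: Counting.} If $s_i=\tau$, then $S\cap B_{s_i}(z_i)=\{z_i\}$. Otherwise $(z_i,s_i)$ is thin and $\rho s_i\in\mathcal R$. In that case $S(z_i,s_i)$ is covered by $C(n)\rho^{3-n}$ balls of radius $\rho s_i$, and so
$$\#S(z_i,s_i)\leq C(n)\rho\,K(\bar\theta)(s_i/\tau)^{n-2}.$$
The other points $z'$ of $S\cap B_{s_i}(z_i)$ satisfy $\theta(z',16T\rho s_i)\leq\theta(z',s_i)<\bar\theta-\delta$. They are covered by $C(n)\rho^{-n}$ balls of radius $\rho s_i$, so their number is at most $C(n)\rho^{-2}K(\bar\theta-\delta)(s_i/\tau)^{n-2}$. Summing over $i$ and using \eqref{E:sum}, we obtain
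$$K(\bar\theta)\leq C(n)\big(1+\rho K(\bar\theta)+\rho^{-2}K(\bar\theta-\delta)\big).$$
Choosing $\rho$ with $C(n)\rho\leq\frac12$ proves \eqref{E:recursion}.

Since $\theta$ is bounded, finitely many applications of \eqref{E:recursion} bound $K(\sup\theta)$ independently of $\tau$. If $\tau\leq r\leq\rho r_2$, there is $R\in\mathcal R$ with $r\leq R\leq r/\rho$, and this proves (i) for such $r$. Larger $r$ are handled by covering $Z_*$ with a fixed finite number of balls of radius $\rho r_2$.

\textbf{Step 4: Rectifiability.} By (i), the measure $\mu=\CH^{n-2}\res Z_*$ is finite and satisfies $\mu(B_s(z))\leq Cs^{n-2}$ for all $z$ and $s$. By \eqref{E:beta}, Fubini's theorem and \eqref{E:telescope},
$$\int\int_0^{r_1}\beta_\mu^2(x,s)\frac{\ext s}s\,\ext\mu(x)\leq C\int\int_0^{r_1}W(z,s)\frac{\ext s}s\,\ext\mu(z)\leq C\mu(Z_*)<\infty.$$
Theorem \ref{thm:AT} now gives (ii). The conclusions are unaffected by undoing the linear changes of variables in Section \ref{sec:normal}, so the proof is complete.
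\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:C}}\label{sec:apps}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Some tangent cone to $V$ at $X_0$ is a plane of multiplicity $Q'$. After a rotation and a homothety, we may therefore assume that $X_0=0$, and that $V$ is as close as we wish to $Q'|P_0|$ in $B_2^{n+k}(0)$, as a varifold, in mass, and in Hausdorff distance of supports. By Definition \ref{defn:eps}(I), $V\res(\R^k\times B_{1/2})=\mathbf{v}(u)$, where $\sup|u|+\Lip(u)$ is as small as we wish. Comparing masses shows that $u$ is $Q'$-valued. We check the hypotheses of Theorem \ref{thm:B} on $\Omega=B_{1/16}$, with exponent $\alpha'=2\alpha/(n+2)$ and a large $\Lambda$.

\emph{Condition \textnormal{(G)}.} Let $B_r(x)$, $t$ and $\ell$ be as in (G). Then $|D\ell|\leq C(\Lip(u)+t)$ is small. Let $X=(\ell(x),x)$, let $\Gamma$ be a rotation taking the graph of $D\ell$ to $P_0$, and set
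$$V':=(\Gamma\circ\eta_{X,r/4})_\#V\res B_2^{n+k}(0)\in\CV.$$
This varifold is non-zero. The ball $B^{n+k}_{r/2}(X)$ projects into $B_{r/2}(x)$, so the area formula gives $\|V'\|(B_2^{n+k}(0))<(Q+\frac12)\omega_n2^n$. The support of $V'$ is within distance $4t$ of $P_0$, so $\hat E_{V'}\leq Ct<\eps$. By (I) applied to $V'$, almost every tangent plane of $V$ in $B^{n+k}_{r/8}(X)$ is within $Ct$ of the graph of $D\ell$. This ball contains the graph of $u$ over $B_{r/16}(x)$. Hence $|Du_\nu-D\ell|\leq Ct$ a.e.\ on $B_{r/16}(x)$, which implies (G).

\emph{Branch points lie over $Z$.} Let $X=(y,z)\in\B_V^{Q'}$ with $z\in\Omega$. As $P_X$ is tangent to the graph of $u$, the plane $X+P_X$ is the graph of an affine map $\ell_z$ with small slope. By (II), the function $f=\max_\nu|u_\nu-\ell_z|$ satisfies $\int_{B_r(z)}f^2\leq Cr^{n+2+2\alpha}$ for $r<\frac14$. Since $\Lip(f)\leq1$, it follows that $\sup_{B_r(z)}f\leq Cr^{1+\alpha'}$. So $z\in Z$ if $\Lambda$ is large, and in particular $0\in Z$.

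\emph{Non-triviality.} If $u_f$ vanished near $0$, then near $0$ the varifold $V$ would be $Q'$ times the stationary graph of $u_a$. This function has small Lipschitz constant, so it is smooth by Allard's theorem \cite{All72}. This is impossible, since $0$ is a singular point.

Theorem \ref{thm:B} therefore applies. Over each $z\in Z$ the support of $V$ consists of the single point $(u_a(z),z)$. So for small $\rho$, the set $S$ is contained in the image of $Z_*$ under the Lipschitz map $z\mapsto(u_a(z),z)$. This gives (ii) and (iii). By taking maximal $\tau$-separated sets, we also see that $S\cap B_r^{n+k}(X)$ is covered by $C(r/\tau)^{n-2}$ balls of radius $2\tau$. This gives both bounds in (i).

A limit of points of $S$ is singular and lies over $Z$. By \eqref{E:Z} and (G), its tangent cone is a plane of multiplicity $Q'$. Thus $S$ is compact. Finally, countably many sets of the form $S$ cover $\B_V\cap\{\Theta_V\leq Q\}$, which proves the last assertion.
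\end{proof}

For Theorem \ref{thm:C} we use two elementary facts about a $C^{1,\alpha}$ function $u$; see \cite[Section 2.2]{Luc26a}.
\begin{itemize}
\item[(J1)] Along any segment $t\mapsto x+t\zeta$, the jet of $u$ has a continuous selection $(y_\nu(t),p_\nu(t))$ with $y_\nu'=p_\nu\zeta$ and $|p_\nu(t)-p_\nu(0)|\leq C(Q)[Du]_\alpha|t\zeta|^\alpha$.
\item[(J2)] Suppose that the jet at $x_0$ is $\sum_jQ_j\llbracket(y^j,p^j)\rrbracket$, with distinct pairs $(y^j,p^j)$. Then near $x_0$ we have $u=\sum_ju^j$, where $u^j$ is a $Q_j$-valued $C^{1,\alpha}$ function whose jet at $x_0$ is $Q_j\llbracket(y^j,p^j)\rrbracket$.
\end{itemize}
The next lemma is a standard removability argument for continuous vector fields.

\begin{lemma}\label{lemma:pieces}
If $\mathbf{v}(u)$ is stationary, then each $\mathbf{v}(u^j)$ in \textnormal{(J2)} is stationary over a neighbourhood of $x_0$.
\end{lemma}

\begin{proof}
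We treat $u^1$, working in a small ball about $x_0$. Let $\Sigma$ be the relatively closed set where $u^1$ shares a value with some $u^j$, $j\neq1$. Only indices $j$ with $y^j=y^1$ contribute, and for these $p^j\neq p^1$. For such $j$, choose $\zeta\in\R^n$ and $\zeta'\in\R^k$ with $\zeta'\cdot(p^1-p^j)\zeta>0$. Arrange the values of $\zeta'\cdot u^1$ in increasing order, and do the same for $\zeta'\cdot u^j$. Any difference of a function from the first list and one from the second is Lipschitz, and its derivative along $\zeta$ has a positive lower bound near $x_0$. So its zero set lies in a Lipschitz hypersurface. Thus $\Sigma$ lies in finitely many Lipschitz hypersurfaces.

Fix a $C^1$ vector field $\Psi$ on $\R^{n+k}$. For a function $\phi\in C^1_c$ of $x$, the area formula gives
$$\delta\mathbf{v}(u^1)(\phi\Psi)=\int\phi\,g+G\cdot D\phi\ \ext x,$$
where $g$ and $G$ are continuous because the jet of $u^1$ is continuous. This vanishes if $\spt\phi\cap\Sigma=\emptyset$, since over $\spt\phi$ the graph of $u^1$ is then at positive distance from the other pieces.

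For general $\phi$, use a partition of unity $\{\zeta_i\}$ adapted to a grid of size $\tau$, with $|D\zeta_i|\leq C/\tau$. Only $O(\tau^{1-n})$ of the functions $\phi\zeta_i$ have supports meeting $\Sigma$. For each of them we may subtract a constant from $G$ without changing the integral. By uniform continuity, each therefore contributes $o(\tau^{n-1})$, uniformly in $i$. Letting $\tau\to0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The statements are local. So we may assume that $\Omega$ is a ball on which $u$ is Lipschitz and $[Du]_\alpha<\infty$, and that $\alpha<1$. By (J1), $\mathcal K_u\subset Z$ for large $\Lambda$.

Let $B_r(x)$, $t$ and $\ell$ be as in (G). Apply (J1) on a segment of length $r/2$ starting at $x'\in B_{r/2}(x)$, in a unit direction $\zeta$. This gives
$$\tfrac r2|(Du_\nu(x')-D\ell)\zeta|\leq2tr+Cr^{1+\alpha}.$$
Since $r\leq t\leq1$, condition (G) holds.

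Near a point of $\B_u\cap\mathcal K_u$ the function $u_f$ cannot vanish identically, since $u_a$ is $C^1$. So Theorem \ref{thm:B} applies at every point of the relatively closed set $\B_u\cap\mathcal K_u$. Each compact subset of it is therefore countably $(n-2)$-rectifiable, with finite $\CH^{n-2}$-measure and finite upper Minkowski content.

We now show by induction on $Q$ that $\B_u$ is covered by countably many countably $(n-2)$-rectifiable sets of finite $\CH^{n-2}$-measure. For $Q=1$ the set $\B_u$ is empty. For $Q\geq2$ we have just treated $\B_u\cap\mathcal K_u$. Near a point outside $\mathcal K_u$, (J2) and Lemma \ref{lemma:pieces} decompose $u$ into $C^{1,\alpha}$ functions $u^j$ with stationary graphs and fewer than $Q$ values. There $\B_u\subset\bigcup_j\B_{u^j}$, so the induction hypothesis applies. When $Q=2$, this also shows that $\B_u\subset\mathcal K_u$.

Finally, sets of finite $\CH^{n-2}$-measure in $\R^n$ have zero $2$-capacity. See \cite[Section 4.7]{EG15} for $n\geq3$; for $n=2$ such sets are finite, and one uses a logarithmic cut-off. Countable subadditivity of capacity completes the proof.
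\end{proof}

\end{document}
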